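\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\1{\mathbf 1}
\newcommand\gS{\mathfrak S}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\jp[1]{\langle #1\rangle}
\renewcommand\phi{\varphi}
\renewcommand\epsilon{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ran}{Ran}

\title[Random potentials in $\ell^p$ and Schatten bounds]{Scattering by random potentials in $\ell^p$\\ and the lattice resolvent in Schatten spaces}
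\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Schr\"odinger operators on $\Z^d$, $d\ge2$, whose potential is an arbitrary $\ell^p$ function multiplied by independent centered random variables. We prove that almost surely the wave operators exist if $p<2d$, and that on $\Z^2$ they are complete if $p\le3$. Neither exponent can be increased. This decides the range $3\le p<4$ left open by Bourgain's work on $\Z^2$. The proofs start from bounds on the free resolvent.
\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns the scattering of lattice waves by a random potential whose size is controlled only through an $\ell^p$ norm. Let $d\ge2$ and consider in $\ell^2(\Z^d)$ the operators
$$
(H_0u)(x)=-\sum_{|y-x|=1}u(y),\qquad H=H_0+V,\qquad V(x)=v(x)\,\omega_x .
$$
The \emph{envelope} $v$ is a fixed real function. The $\omega_x$ are independent real random variables with
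\begin{equation}\label{eq:omega}
\E\,\omega_x=0,\qquad \E\,\omega_x^2=1,\qquad \sup_x\E|\omega_x|^k<\infty\quad\text{for all }k,
\end{equation}
for instance random signs or standard Gaussians. We ask for which $p$ the assumption $v\in\ell^p$ guarantees that the wave operators
$$
W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0}
$$
exist almost surely, and for which $p$ they are complete, meaning that their range is the absolutely continuous subspace $\mathcal H_{\rm ac}(H)$.

If the randomness is ignored, Cook's method gives existence for $p<d$. The Stein--Tomas theorem gives completeness for $p\le(d+1)/2$, at energies where the Fermi surface is curved \cite{IS,Ta}. Random envelopes with a power-like bound have been studied in \cite{Kr,RS,B1,B2,De}; see the survey \cite{DK}. The result closest to ours is due to Bourgain \cite{B1}. For $d=2$ and Bernoulli or Gaussian variables, he proved existence and completeness under either of the conditions
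\begin{equation}\label{eq:bourgain}
\jp{x}^{1/2+\epsilon}v\in\ell^\infty(\Z^2)\qquad\text{or}\qquad \jp{x}^{\epsilon}v\in\ell^3(\Z^2),
\end{equation}
where $\jp x=(1+|x|^2)^{1/2}$. The first condition scales like $\ell^p$ with $p<4$. In the second, $3=d+1$ is twice the Stein--Tomas exponent, and the same barrier appears in the eigenvalue bounds of Cuenin and Merz \cite{CM} on $\R^d$. To our knowledge, the question of what happens for $d+1\le p<2d$ has been open since \cite{B1}.

The range $p<2d$ is also the one in which H\"older's inequality implies Simon's condition $\sum v(x)^2\jp x^{1-d}<\infty$. Simon \cite{Si} conjectured that its continuum version preserves the absolutely continuous spectrum for every potential, and this was recently disproved by Becker and Yang \cite{BY}. For small constant envelopes and $d\ge3$, a proof of absolutely continuous spectrum has been announced in \cite{OA}. That result does not address irregular envelopes or wave operators.

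Our main result (Theorem \ref{thm:main}) is that, in every dimension $d\ge2$,
\begin{equation}\label{eq:intro1}
v\in\ell^p,\ p<2d\quad\Longrightarrow\quad W_\pm\ \text{exist almost surely.}
\end{equation}
If the $\omega_x$ have densities, the spectrum of $H$ in $[-2d,2d]$ is moreover purely absolutely continuous. We also show that
\begin{equation}\label{eq:intro2}
v\in\ell^{d+1}\quad\Longrightarrow\quad W_\pm\ \text{are almost surely complete on }J:=\{2d-4<|E|<2d\}.
\end{equation}
For $d=2$ the set $J$ is the spectrum of $H_0$ with three points removed, so this is full completeness, without the weight in \eqref{eq:bourgain}.

Both exponents are optimal (Theorem \ref{thm:opt}): existence can fail for every $p>2d$, and completeness can fail for every $p>d+1$. The question on $\Z^2$ therefore has two different answers. For $3<p<4$, existence and absolute continuity persist, while completeness does not.

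The passage beyond the Stein--Tomas exponent can be described in terms of an orthonormal system. Let $G_0=(H_0-z)^{-1}$. If $\psi$ is a fixed wave, the mean intensity of the wave which $V$ scatters out of it is
\begin{equation}\label{eq:intensity}
\E\,|G_0V\psi|^2=\sum_x|\psi(x)|^2\,|G_0v\,\delta_x|^2 .
\end{equation}
This is the density generated by the oscillatory integral operator $G_0v$ from the orthonormal system $(\delta_x)$, with coefficients which are bounded but not summable. Frank and Sabin \cite{FS1,FS2} showed how to estimate such densities: they are dual to Schatten norms, and at the Hilbert--Schmidt end only the size of the kernel matters. Our density bound can be put in this form. In our setting the Hilbert--Schmidt bound holds for all $p<2d$, although the operator norm of $vG_0v$ is out of control for $p>d+1$.

To go from \eqref{eq:intensity} to the full resolvent, we first replace each value of the potential by its complex self-energy and then reveal the random values one at a time, in a random order. The sites not yet revealed absorb. This gives an operator norm bound for free and controls the drift of the resulting process, while the density bound controls its fluctuations. Subtracting the self-energy is a familiar device \cite{B2,BDH}. Exchanging absorption for randomness along a martingale is modelled on the method of characteristics in random matrix theory; see, e.g., \cite{vSW}.

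Several questions remain. We do not decide existence at the endpoint $p=2d$. For $d\ge3$ we do not determine the threshold for completeness outside $J$. For singular distributions, such as random signs, we do not exclude singular spectrum embedded in $[-2d,2d]$. Finally, our proof uses that each random variable multiplies an operator of rank one, and it does not cover $\R^d$.

Section \ref{sec:free} contains the Schatten bounds, Section \ref{sec:wave} the proofs of \eqref{eq:intro1} and \eqref{eq:intro2}, and Section \ref{sec:opt} the counterexamples. The estimates on the free Green's function are proved in the appendix.

\section{Schatten bounds on the free resolvent}\label{sec:free}

We write $\|\cdot\|$ for the $\ell^2$ norm and the operator norm, $\|\cdot\|_p$ for the $\ell^p$ norm, and $\gS^p$ for the Schatten classes. The operator $H_0$ is the Fourier multiplier $e(\xi)=-2\sum_j\cos\xi_j$ on $\T^d$. A compact interval $I\subset(-2d,2d)\setminus2\Z$ is called \emph{admissible}. Unless stated otherwise,
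$$
z=E+i\eta,\qquad E\in I,\qquad 0<\eta\le1,
$$
and constants may depend on $I$ but not on $z$. The kernel of $G_0=G_0(z)$ is $G_0(x,y)=G_0(z;x-y)$, and we put $g=g(z)=G_0(z;0)$.

\begin{theorem}\label{thm:schatten}
Let $d\ge2$ and let $I$ be admissible.

\emph{(a)} Let $2<p<2d$. There are $\theta>0$, $r\in(1,\infty)$ and a function $M$ with
$\sup_\eta\int_IM(E+i\eta)^2\,dE<\infty$ such that, for all $v\in\ell^p$,
\begin{equation}\label{eq:b}
\|vG_0\delta_x\|\le M(z)\,b(x),\qquad\text{where}\quad b(x):=\big\|\jp{\cdot-x}^{-\theta}v\big\|_p,\qquad \|b\|_{2r}\le C\|v\|_p .
\end{equation}
Consequently, for every orthonormal system $(f_j)$ in $\ell^2$ and all coefficients $(\nu_j)$,
\begin{equation}\label{eq:ons}
\Big\|\sum_j\nu_j|G_0vf_j|^2\Big\|_r\le CM(z)^2\|v\|_p^2\,\sup_j|\nu_j| .
\end{equation}

\emph{(b)} If $I\subset J$, then
\begin{equation}\label{eq:sob}
\|W_1G_0W_2\|_{\gS^{d+1}}\le C\|W_1\|_{d+1}\|W_2\|_{d+1}.
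\end{equation}
\end{theorem}

Bounds of type (b) are known. They were proved for the Laplacian on $\R^d$ in \cite{FS1} and for more general symbols in \cite{Cu,Ta}. We include the short proof, which follows \cite{FS2}. Part (a) requires no curvature.

\begin{remark}
By duality, \eqref{eq:ons} says that $\|WG_0v\|_{\gS^2}\le CM(z)\|W\|_{2r'}\|v\|_p$. It will be essential that $r$ is finite. This means that the density $\|vG_0\delta_x\|^2$ is large at few points only, and it takes the place of the weight in \eqref{eq:bourgain}.
\end{remark}

We need the following facts, which are proved in the appendix.

\begin{lemma}\label{lem:green}
Let $I$ be admissible.
\begin{enumerate}
\item[(i)] We have $\im g\ge c>0$ and $|G_0(z;x)|\le C$. If $I\subset J$, then $|G_0(z;x)|\le C\jp x^{-(d-1)/2}$.
\item[(ii)] If $I\subset J$, there is an analytic family of operators $U_\zeta$, bounded in the strip $-1\le\re\zeta\le\frac{d-1}2$, with the following properties uniformly in $z$. We have $\|G_0-U_0\|\le C$, we have $\|U_\zeta\|\le C$ for $\re\zeta=-1$, and the kernel of $U_\zeta$ is bounded by $C$ for $\re\zeta=\frac{d-1}2$.
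\item[(iii)] For every $q>2d/(d-1)$ there is $\theta>0$ such that
$$
\sup_{0<\eta\le1}\int_I\big\|\jp\cdot^\theta G_0(E+i\eta;\cdot)\big\|_q^2\,dE<\infty .
$$
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:schatten}]
(a) Define $q$ by $1/p+1/q=1/2$, so that $q>2d/(d-1)$, and let $M(z)$ be the norm in Lemma \ref{lem:green}(iii). The first inequality in \eqref{eq:b} is H\"older's. Since $b^p=|v|^p*\jp\cdot^{-\theta p}$, the second follows from Young's inequality once $2r>\max\{p,d/\theta\}$. By Bessel's inequality and the symmetry of the kernel, $\sum_j|(G_0vf_j)(x)|^2\le\|vG_0\delta_x\|^2$. This gives \eqref{eq:ons}.

(b) On the two boundary lines of the strip we have, respectively,
$$
\|W_1U_\zeta W_2\|\le C\|W_1\|_\infty\|W_2\|_\infty,\qquad \|W_1U_\zeta W_2\|_{\gS^2}\le C\|W_1\|_2\|W_2\|_2 .
$$
Complex interpolation with parameter $2/(d+1)$ yields \eqref{eq:sob} for $U_0$. The remainder satisfies $\|W_1(G_0-U_0)W_2\|_{\gS^{d+1}}\le C\|W_1\|_{d+1}\|W_2\|_\infty$.
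\end{proof}

\section{Wave operators}\label{sec:wave}

\subsection{Statement of the main result}

\begin{theorem}\label{thm:main}
Let $d\ge2$, assume \eqref{eq:omega}, and let $v\in\ell^p(\Z^d)$ for some $p<2d$. Then the following hold almost surely.
\begin{enumerate}
\item[(a)] The wave operators $W_\pm$ exist. In particular, $H$ has absolutely continuous spectrum of infinite multiplicity on $[-2d,2d]$.
\item[(b)] If every $\omega_x$ has an absolutely continuous distribution, the spectrum of $H$ in $[-2d,2d]$ is purely absolutely continuous.
\item[(c)] If $v\in\ell^{d+1}$, then $\1_J(H)\mathcal H_{\rm ac}(H)\subset\ran W_\pm$. In particular, for $d=2$ and $v\in\ell^3$ the wave operators are complete.
\end{enumerate}
\end{theorem}

We may assume that $p\ge2$, $v\ge0$ and $v\not\equiv0$. Since $\E\|V\|_p^p<\infty$, the operator $V$ is almost surely compact. By complex conjugation it suffices to treat $W_+$. We write $G=(H-z)^{-1}$, and $[Y]_k=(\E|Y|^k)^{1/k}$ for a random variable $Y$. Constants may depend on $k$, on $v$ and on the moments in \eqref{eq:omega}.

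\subsection{Ingredients in the proof}\label{sec:ingr}

Fix an admissible $I$ and $p_1\in(p,2d)$. Let $M$ and $b$ be given by Theorem \ref{thm:schatten}(a) with exponent $p_1$. Enumerate $\Z^d=\{x_1,x_2,\dots\}$ so that $b(x_j)$ is nonincreasing. Then $v(x_j)\le b(x_j)\le Cj^{-1/(2r)}$. For $N$ a power of two, put
$$
v_N=v\,\1_{\{x_j:\ j>N\}},\qquad V_N=v_N\,\omega,\qquad G^{(N)}=(H_0+V_N-z)^{-1}.
$$
We have $\|v_N\|_{p_1}\le\|v\|_p^{p/p_1}\|v_N\|_\infty^{1-p/p_1}$, and \eqref{eq:b} gives $\|v_NG_0\delta_x\|\le M(z)\min\{b(x),\|v_N\|_{p_1}\}$. Hence there is $\alpha\in(0,1/2]$ with
\begin{equation}\label{eq:decay}
v(x_j)\le Cj^{-3\alpha},\qquad \|v_NG_0\delta_{x_j}\|\le CM(z)\max\{j,N\}^{-3\alpha}.
\end{equation}
Set $\epsilon(x_j)=\max\{j,N\}^{-\alpha}$. We call $z$ \emph{$N$-regular} if
\begin{equation}\label{eq:regular}
\|v_NG_0\delta_x\|\le\epsilon(x)^2\qquad\text{for all }x\in\Z^d .
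\end{equation}
For each $\eta$, the set of $E\in I$ for which this fails has measure at most $CN^{-2\alpha}$.

The first ingredient says that an approximate solution of the free equation is, with high probability, close to a solution of the random one.

\begin{proposition}\label{prop:res}
Let $k\ge2$ and let $N$ be large, depending on $k$. For every $N$-regular $z$ there is an event $\cA_z$ with $\PP(\cA_z^c)\le CN^{-k}$ and with the following properties. On $\cA_z$ we have $|G^{(N)}(x,x)-g|\le N^{-\alpha}$ for all $x$. If $u,f,r_1,r_2\in\ell^2$ are deterministic and
\begin{equation}\label{eq:quasi}
(H_0-z)u=f+v_Nr_1+\sqrt\eta\,r_2,
\end{equation}
then for every $y\in\Z^d$
\begin{equation}\label{eq:res}
\Big[\1_{\cA_z}\Big(\sqrt\eta\,\|G^{(N)}f-u\|+|(G^{(N)}f-u)(y)|\Big)\Big]_k\le C\big(\|v_Nu\|+\|r_1\|+\|r_2\|\big).
\end{equation}
\end{proposition}

The proof is given in Subsection \ref{sec:proofres}. The events depend measurably on $z$ and involve some auxiliary randomness independent of $\omega$. For given $N$ and $\eta$, let $\cG$ be the random set of $E\in I$ for which $z$ is $N$-regular and $\cA_z$ occurs. By Minkowski's inequality,
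\begin{equation}\label{eq:G}
\big[\,|I\setminus\cG|\,\big]_k\le CN^{-2\alpha}.
\end{equation}

The second ingredient is a version of Cook's criterion in which $\|v\phi(t)\|$ has to be square integrable rather than integrable. The error terms are included for use in Section \ref{sec:opt}.

\begin{proposition}\label{prop:cook}
Let $\phi\in C^1([1,\infty),\ell^2)$ be deterministic and bounded, with $i\phi'-H_0\phi=vr_1+r_2$. Put
$$
u_s(E)=i\int_0^\infty e^{it(E+i/s)}\phi(s+t)\,dt .
$$
Assume that for some admissible $I$, some $\kappa>0$ and all large $s$,
\begin{gather}
\sup_x\int_s^\infty|\phi(t,x)|^2dt+\int_s^\infty\big(\|v\phi\|^2+\|r_1\|^2+t\|r_2\|^2\big)\,dt\le Cs^{-2\kappa},\label{eq:c1}\\
\sup_{E\in I}\|u_s(E)\|^2\le Cs,\qquad \int_{\R\setminus I}\|u_s(E)\|^2\,dE\le C.\label{eq:c2}
\end{gather}
Then $\lim_{t\to\infty}e^{itH}\phi(t)$ exists almost surely.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:cook} assuming Proposition \ref{prop:res}]
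We may assume $\kappa\le1$. Let $\Omega(t)=e^{itH}\phi(t)$ and $\eta=1/s$, and let $N$ be a power of two comparable to $s^{\kappa/2}$. In $L^2(\R,dE;\ell^2)$ consider
$$
A=\sqrt{\eta/\pi}\;G(E+i\eta)\phi(s),\qquad B=\sqrt{\eta/\pi}\;u_s(E).
$$
By Plancherel's theorem,
$$
D(s)^2:=2\eta\int_0^\infty e^{-2\eta t}\|\Omega(s+t)-\Omega(s)\|^2\,dt=\|A-B\|^2=\|A\|^2-\|B\|^2-2\re\langle A-B,B\rangle .
$$
We have $\big|\frac d{dt}\|\phi\|^2\big|\le2\|v\phi\|\|r_1\|+2\|\phi\|\|r_2\|$. By \eqref{eq:c1} and the Cauchy--Schwarz inequality on dyadic intervals, $\|\phi(t)\|^2$ varies by at most $Cs^{-\kappa}$ on $[s,\infty)$. Thus $\|A\|^2-\|B\|^2\le Cs^{-\kappa}$. Splitting the inner product according to $\cG$ and using \eqref{eq:c2}, we get
\begin{equation}\label{eq:D}
D(s)^2\le Cs^{-\kappa/2}+C|I\setminus\cG|^{1/2}+C\int_\cG\sqrt\eta\,\|G\phi(s)-u_s\|\,dE .
\end{equation}

Define $\hat r_1,\hat r_2$ from $r_1,r_2$ in the same way as $u_s$ is defined from $\phi$. Integration by parts gives
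$$
(H_0-z)u_s=f-v_N\hat r_1-\hat r_2,\qquad f:=\phi(s)-(v-v_N)\hat r_1 .
$$
By \eqref{eq:c1} and Plancherel's theorem, each of the functions
$$
\|vu_s\|,\qquad \|\hat r_1\|,\qquad \eta^{-1/2}\|\hat r_2\|,\qquad |u_s(E)(x)|\quad(x\text{ fixed})
$$
has $L^2(dE)$ norm at most $Cs^{-\kappa}$. Moreover,
$$
G\phi(s)-u_s=(G^{(N)}f-u_s)-Gh,\qquad h:=(V-V_N)G^{(N)}f-(v-v_N)\hat r_1,
$$
and $h$ is supported in $\{x_1,\dots,x_N\}$. Since $\int_\R\eta\|G\delta_x\|^2dE=\pi$, the integral in \eqref{eq:D} is at most
$$
\int_\cG\sqrt\eta\,\|G^{(N)}f-u_s\|\,dE+\sqrt\pi\sum_{j\le N}\Big(\int_\cG|h(x_j)|^2\,dE\Big)^{1/2}.
$$
By \eqref{eq:res} with exponent $2k$ and the inequalities of H\"older and Minkowski, the $[\cdot]_k$ norm of this expression is at most $CNs^{-\kappa}$. Together with \eqref{eq:G}, this shows that $[D(s)^2]_k\le C_ks^{-4c}$, with $c>0$ independent of $k$.

We take $k$ large and apply the Borel--Cantelli lemma. Almost surely, $D(s)\le s^{-c}$ for all large integers $s$. If $s\le s'\le2s$, comparing $\Omega(s)$ and $\Omega(s')$ with $\Omega(t)$ and averaging over $t\in[2s,3s]$ gives
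$$
\|\Omega(s)-\Omega(s')\|\le C\big(D(s)+D(s')\big).
$$
Hence $\Omega$ converges along the integers. Finally, $\|\Omega'\|\le\|V\phi\|+\|vr_1+r_2\|$. Its integral over $[s,s+1]$ tends to zero, by \eqref{eq:c1} and because $V$ vanishes at infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a) and (b) assuming Proposition \ref{prop:res}]
(a) Let $\hat\phi_0$ be smooth and compactly supported in $\{\xi:\ e(\xi)\in\operatorname{int}I,\ \cos\xi_j\ne0\text{ for all }j\}$. As $I$ varies, such $\phi_0$ span a dense subspace. Let $\phi(t)=e^{-itH_0}\phi_0$. By stationary phase and H\"older's inequality,
\begin{equation}\label{eq:disp}
\|\phi(t)\|_\infty\le Ct^{-d/2},\qquad \|v\phi(t)\|\le\|v\|_p\|\phi(t)\|_\infty^{2/p}\|\phi(t)\|^{1-2/p}\le Ct^{-d/p}.
\end{equation}
Since $p<2d$, condition \eqref{eq:c1} holds with $r_1=r_2=0$. Here $u_s=G_0\phi(s)$, and the spectral measure of $\phi_0$ has a bounded density supported in the interior of $I$. This gives \eqref{eq:c2}, and Proposition \ref{prop:cook} applies.

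(b) Fix $I$ and $x$. We claim that $\im G(E+i0)(x,x)>0$ for almost every $(E,\omega)$ with $E\in I$. Let $c$ be as in Lemma \ref{lem:green}(i), and let $N$ be large, with $x\in\{x_1,\dots,x_N\}$. By \eqref{eq:G}, for each $\eta$ the set of $(E,\omega)$ where $\im G^{(N)}(x,x)<c/2$ has measure at most $CN^{-2\alpha}$. The boundary values
$$
\mathsf A=\big(G^{(N)}(E+i0)(x_i,x_j)\big)_{i,j\le N}
$$
exist almost everywhere, and by Fatou's lemma the same bound holds for them. The corresponding matrix for $G$ is $(1+\mathsf A\mathsf V)^{-1}\mathsf A$, with $\mathsf V=\operatorname{diag}(V(x_j))$, whenever the inverse exists. The imaginary part of its $(x,x)$ entry is a rational function of $\omega_{x_1},\dots,\omega_{x_N}$, and $\mathsf A$ does not depend on these variables. If this function is positive at the origin, it is nonzero almost everywhere. Letting $N\to\infty$ proves the claim.

We conclude by spectral averaging, as in \cite{SW}. Let $v(x)\ne0$, and let $F(z)$ be the value of $G(x,x)$ when $\omega_x$ is set to zero, so that $G(x,x)^{-1}=F^{-1}+v(x)\omega_x$. Let $Z$ be the set of $E\in[-2d,2d]$ at which $F$ does not have a finite boundary value with positive imaginary part. This set does not depend on $\omega_x$, and by the claim it is almost surely a null set. It carries the singular part, on $[-2d,2d]$, of the spectral measure $\mu$ of $\delta_x$. Since $\int\mu(Z)\,d\omega_x=|Z|/v(x)=0$, this singular part vanishes almost surely. On the orthogonal complement of the cyclic subspace generated by $\{\delta_x:v(x)\ne0\}$ we have $H=H_0$, and the proof is complete.
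\end{proof}

\begin{remark}
For $d=2$, parts (a) and (b) hold under a weaker assumption, namely that Simon's sum
$$
\mathcal I(x)=\sum_yv(y)^2\jp{x-y}^{-1}
$$
belongs to $\ell^r$ for some finite $r$. Indeed, comparing with $\mathcal I(x')$ for $|x'-x|\le L$ gives
$$
\sum_yv(y)^2(L+|x-y|)^{-1}\le CL^{-2/r}\qquad\text{for all }x\text{ and }L\ge1 .
$$
The free waves used above satisfy $\int_s^\infty|\phi(t,y)|^2dt\le C(s+|y|)^{-1}$, so \eqref{eq:c1} follows. Enumerate the sites by decreasing $\mathcal I\ge v^2$. Lemma \ref{lem:green}(i) bounds $\|v_NG_0\delta_x\|^2$ both by $C\mathcal I(x)$ and by $CLN^{-1/r}+CL^{-2/r}$. With $L=N^{1/(2r)}$ this gives \eqref{eq:decay}, and nothing else about $v$ is used.
\end{remark}

\subsection{Proof of Proposition \ref{prop:res}}\label{sec:proofres}

\emph{Step 1. The interpolating resolvents.} For each $m$, let $(n_t)_{2^m<t\le2^{m+1}}$ be a uniformly random ordering of the block $\{x_j:2^m<j\le2^{m+1}\}$. These orderings are independent of each other and of $\omega$. For integers $t\ge N$ put $v_t=v\,\1_{\{n_s:\,s>t\}}$, which agrees with the earlier notation when $t$ is a power of two. Define
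$$
R_t=\big(H_0+(v_N-v_t)\,\omega-g\,v_t^2-z\big)^{-1}.
$$
Let $\cF_t$ be generated by the pairs $(n_s,\omega_{n_s})$ with $N<s\le t$, and let $\E_t$ denote the conditional expectation given $\cF_t$. The operator $R_t$ is $\cF_t$-measurable, has a symmetric kernel and satisfies $\|R_t\|\le1/\eta$. Almost surely it converges in norm to $G^{(N)}$ as $t\to\infty$.

For every $f\in\ell^2$ we have the identity
$$
\im\langle f,R_tf\rangle=\eta\|R_tf\|^2+(\im g)\|v_tR_tf\|^2 .
$$
Put $\Gamma_t=(\eta+v_t^2)^{1/2}$. Since $\im g\ge c$, the choices $f=\Gamma_tf'$ and $f=\delta_x$ give, for every realization,
\begin{equation}\label{eq:ward}
\|\Gamma_tR_t\Gamma_t\|\le C,\qquad \|\Gamma_tR_t\delta_x\|^2\le C|R_t(x,x)| .
\end{equation}

Let $\sigma\in[N,\infty]$ be the first $t$ at which one of the inequalities
\begin{equation}\label{eq:stop}
\|v_tR_t\delta_x\|\le\epsilon(x),\qquad |R_t(x,y)-G_0(x,y)|\le\epsilon(x),\qquad x,y\in\Z^d,
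\end{equation}
fails. We define $\cA_z=\{\sigma=\infty\}$. On this event the asserted bound on $G^{(N)}(x,x)$ is clear.

\emph{Step 2. The initial time.} Let $\cE$ be the sum of the three norms on the right side of \eqref{eq:res}. By \eqref{eq:quasi},
$$
u-R_Nf=R_N\big(v_N(r_1-gv_Nu)+\sqrt\eta\,r_2\big)=R_N\Gamma_Nf',\qquad\|f'\|\le C\cE .
$$
Hence, by \eqref{eq:ward},
\begin{equation}\label{eq:init}
\|v_NR_Nf\|+\sqrt\eta\,\|R_Nf-u\|\le C\cE,\qquad |(R_Nf-u)(y)|\le C|R_N(y,y)|^{1/2}\cE .
\end{equation}
Take $f=\delta_x$ and $u=G_0\delta_x$. Using \eqref{eq:regular} and $R_N-G_0=gR_Nv_N^2G_0$, we find
\begin{equation}\label{eq:init2}
\|v_NR_N\delta_x\|\le C\epsilon(x)^2,\qquad |R_N(x,y)-G_0(x,y)|\le C\epsilon(x)^2\epsilon(y)^2 .
\end{equation}
In particular $|R_N(y,y)|\le C$, and $\sigma>N$ when $N$ is large.

\emph{Step 3. The martingale estimate.} Fix $f\in\ell^2$ and put $\psi_t=R_{\min\{t,\sigma\}}f$. We claim that for every power of two $L\ge N$ and every $y$,
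\begin{equation}\label{eq:mart}
\begin{split}
\Big[\sup_{t\ge L}\Big(L^{\alpha/2}\|v_t(\psi_t-\psi_L)\|+\sqrt\eta\,\|\psi_t-\psi_L\|&+|(\psi_t-\psi_L)(y)|\Big)\Big]_k\\
&\le C\big[\1_{\sigma>L}\|v_L\psi_L\|\big]_k .
\end{split}
\end{equation}

Let $N<t\le\sigma$ and write $n=n_t$, $h=R_{t-1}(n,n)$ and $\Delta=v(n)\omega_n+gv(n)^2$. The rank-one formula gives
\begin{equation}\label{eq:step}
\psi_t-\psi_{t-1}=-\tau_t\,\psi_{t-1}(n)\,R_{t-1}\delta_n,\qquad \tau_t=\frac{\Delta}{1+\Delta h}.
\end{equation}
Since \eqref{eq:stop} holds at time $t-1$, we have $|h-g|\le\epsilon(n)\le Ct^{-\alpha}$. For real $a$ we have $|1+ah|\ge\im h/|h|$. As $v(n)$ is small, $|1+\Delta h|\ge c$ whatever the value of $\omega_n$. Therefore $|\tau_t|\le Cv(n)(1+|\omega_n|)$ and $\tau_t=\Delta-\Delta^2h+O(|\Delta|^3)$. By \eqref{eq:omega},
\begin{equation}\label{eq:beta}
\E\big(\tau_t\mid\cF_{t-1},\,n_t=n\big)=v(n)^2\beta_t(n),\qquad \beta_t(n)=g-h+O(v(n))=O(t^{-\alpha}).
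\end{equation}
This cancellation is the reason for the term $-gv_t^2$ in $R_t$.

Define
$$
X_L=\1_{\sigma>L}\,v_L\psi_L,\qquad X_t=X_{t-1}+v_t(\psi_t-\psi_{t-1}),\qquad X^*=\sup_{t\ge L}\|X_t\| .
$$
On $\{\sigma\le L\}$ all these vanish. On $\{\sigma>L\}$, the vector $X_t$ equals $v\psi_t$ at the sites $n_s$ with $s>t$, and it equals $v(n_s)\psi_{s-1}(n_s)$ at the sites $n_s$ with $L<s\le t$. Thus, with $a_t=\1_{t\le\sigma}v(n_t)|\psi_{t-1}(n_t)|$,
\begin{equation}\label{eq:sq}
\1_{\sigma>L}\|v_t\psi_t\|\le X^*,\qquad \sum_{t>L}a_t^2\le(X^*)^2,\qquad \|v_t(\psi_t-\psi_L)\|\le\|X_t-X_L\| .
\end{equation}

Consider, for $t>L$, the three sequences
$$
d_t^1=v_t(\psi_t-\psi_{t-1}),\qquad d_t^2=\sqrt\eta\,(\psi_t-\psi_{t-1}),\qquad d_t^3=(\psi_t-\psi_{t-1})(y).
$$
By \eqref{eq:step}, \eqref{eq:stop} and \eqref{eq:ward},
\begin{equation}\label{eq:size}
\|d_t^1\|\le Ct^{-\alpha}a_t(1+|\omega_{n_t}|),\qquad \|d_t^2\|+|d_t^3|\le Ca_t(1+|\omega_{n_t}|).
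\end{equation}
The small factor in the first bound is supplied by the density $\|v_{t-1}R_{t-1}\delta_{n_t}\|^2$.

Given $\cF_{t-1}$, the site $n_t$ is uniform on the set $S_t$ of sites of the current block which have not yet been used. Put $Y_t=\1_{t\le\sigma}\1_{S_t}\beta_t\,v_{t-1}\psi_{t-1}$, so that $\|Y_t\|\le Ct^{-\alpha}X^*$. By \eqref{eq:beta},
$$
\E_{t-1}(\psi_t-\psi_{t-1})=-|S_t|^{-1}R_{t-1}v_{t-1}Y_t,\qquad \E_{t-1}d_t^1=-|S_t|^{-1}K_tY_t,
$$
where $K_t$ is $v_{t-1}R_{t-1}v_{t-1}$ with its diagonal removed. By \eqref{eq:ward}, the operators $K_t$ and $\sqrt\eta\,R_{t-1}v_{t-1}$ are uniformly bounded. By \eqref{eq:stop}, $\|v_{t-1}R_{t-1}\delta_y\|\le1$ for $t\le\sigma$. On the $m$-th block the numbers $|S_t|^{-1}$ add up to at most $m+1$. Hence, for $i=1,2,3$,
\begin{equation}\label{eq:drift}
\sum_{t>L}\|\E_{t-1}d_t^i\|\le CX^*\sum_{2^m\ge L}(m+1)2^{-\alpha m}\le CL^{-\alpha/2}X^* .
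\end{equation}

We now use the Burkholder--Rosenthal inequality \cite{Bu,Pi}. For an adapted sequence $(d_t)$ in a Hilbert space and $k\ge2$, it gives
$$
\Big[\sup_t\Big\|\sum_{s\le t}(d_s-\E_{s-1}d_s)\Big\|\Big]_k\le C\Big[\Big(\sum_t\E_{t-1}\|d_t\|^2\Big)^{1/2}\Big]_k+C\Big(\sum_t\E\|d_t\|^k\Big)^{1/k}.
$$
We also use $[\sum\E_{t-1}a_t^2]_{k/2}\le\frac k2[\sum a_t^2]_{k/2}$, see \cite{Bu}. The variable $a_t$ is determined by $\cF_{t-1}$ and $n_t$, so the factor $1+|\omega_{n_t}|$ in \eqref{eq:size} can be integrated out. Combining \eqref{eq:sq}, \eqref{eq:size} and \eqref{eq:drift}, we obtain
$$
\Big[\sup_{t\ge L}\|X_t-X_L\|\Big]_k\le CL^{-\alpha/2}[X^*]_k,\qquad \Big[\sup_{t}\Big\|\sum_{L<s\le t}d_s^i\Big\|\Big]_k\le C[X^*]_k\quad(i=2,3).
$$
The same bounds hold up to any finite time horizon, on which $X^*$ is bounded. For large $N$ the first one can then be absorbed, giving $[X^*]_k\le2[\,\|X_L\|\,]_k$. Monotone convergence removes the horizon, and \eqref{eq:mart} follows.

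\emph{Step 4. Conclusion.} Inequality \eqref{eq:res} follows from \eqref{eq:init} and from \eqref{eq:mart} with $L=N$. It remains to bound $\PP(\sigma<\infty)$. By the symmetry of the kernels, it suffices to check \eqref{eq:stop} for $x=x_j$ and $y=x_i$ with $i\le j$. Apply \eqref{eq:mart} with $L=N$, $f=\delta_x$ and an exponent $k'$, and use \eqref{eq:init2}. By Chebyshev's inequality, the probability that a given one of these conditions fails at time $\sigma$ is at most $C\epsilon(x_j)^{k'}$. Thus
$$
\PP(\sigma<\infty)\le C\sum_{j\ge1}j\max\{j,N\}^{-\alpha k'}\le CN^{2-\alpha k'} .
$$
The choice $k'=(k+2)/\alpha$ finishes the proof.\qed

\subsection{Proof of Theorem \ref{thm:main}(c)}

Let $I\subset J$ be admissible. Since $d+1<2d$, the operator $W_+$ exists. Let $Q$ be the projection onto $\mathcal H_{\rm ac}(H)\ominus\ran W_+$, which commutes with $H$. As $\eta\to0$, the quantity $\pi^{-1}\eta\|QG\delta_x\|^2$ converges almost everywhere to the density of the spectral measure of $Q\delta_x$. It therefore suffices to prove that, for every $x$,
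\begin{equation}\label{eq:goal}
\sqrt\eta\,\|QG\delta_x\|\to0\quad\text{in measure with respect to }dE\,d\PP,\ E\in I .
\end{equation}
The analogous statement for $G_0$ is true. Indeed, $\|Qe^{-itH_0}\delta_y\|\to\|QW_+\delta_y\|=0$, so that almost surely
\begin{equation}\label{eq:Qfree}
\int_\R\eta\,\|QG_0\delta_y\|^2\,dE\to0 .
\end{equation}

Fix a large $N$ and a site $y$. For $N$-regular $z$, let $\psi_t$ be as in Step 3 with $f=\delta_y$. On $\{\sigma>L\}$ we have
\begin{equation}\label{eq:psiL}
\psi_L=G_0f_L+gG_0v_L^2\psi_L,\qquad f_L=\delta_y-(V_N-V_L)\psi_L .
\end{equation}
The function $f_L$ is supported in $\{y,x_1,\dots,x_L\}$, and $|f_L|\le1+C|V|$ by \eqref{eq:stop}.

Let $m_L=[\1_{\sigma>L}\|v_L\psi_L\|]_2$, which is bounded by \eqref{eq:mart} and \eqref{eq:init2}. For a power of two $L'>L$, the relations \eqref{eq:mart}, \eqref{eq:psiL} and \eqref{eq:sob} give
$$
m_{L'}\le CL^{-\alpha/2}+\big[\1_{\sigma>L}\|v_{L'}\psi_L\|\big]_2\le CL^{-\alpha/2}+C_L\|v_{L'}\|_{d+1}.
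$$
Letting first $L'$ and then $L$ tend to infinity, we see that $m_L\to0$ uniformly in $z$.

By \eqref{eq:sob} we also have $\eta\|G_0v\|^2\le\|vG_0v\|\le C$. So \eqref{eq:mart} and \eqref{eq:psiL} imply
$$
\big[\1_{\cA_z}\sqrt\eta\,\|G^{(N)}\delta_y-G_0f_L\|\big]_2\le Cm_L .
$$
Since $L$ is arbitrary, \eqref{eq:Qfree} now shows that $\1_\cG\sqrt\eta\,\|QG^{(N)}\delta_y\|\to0$ in measure. In the identity
$$
G\delta_x=G^{(N)}\delta_x-\sum_{j\le N}V(x_j)\,G(x_j,x)\,G^{(N)}\delta_{x_j},
$$
the coefficients have finite limits almost everywhere as $\eta\to0$. Hence $\1_\cG\sqrt\eta\,\|QG\delta_x\|\to0$ in measure. Letting $N\to\infty$ and using \eqref{eq:G}, we obtain \eqref{eq:goal}.\qed

\section{Optimality}\label{sec:opt}

\subsection{Statement of the optimality result}

\begin{theorem}\label{thm:opt}
Let $d\ge2$ and let the $\omega_x$ be standard Gaussians.
\begin{enumerate}
\item[(a)] There is $v\in\bigcap_{p>2d}\ell^p$ such that almost surely $W_+$ does not exist.
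\item[(b)] For every $p>d+1$ there is $v\in\ell^p$ such that almost surely $W_+$ exists, but its range does not contain $\1_J(H)\mathcal H_{\rm ac}(H)$.
\end{enumerate}
\end{theorem}

In (a) the envelope is constant on shells thicker than the mean free path. In (b) it is supported near a thin paraboloid. A wave inside hits this random wall at a grazing angle and is reflected coherently, with a finite total loss. Deterministic potentials with an extra channel of paraboloidal shape go back to Yafaev \cite{Ya}.

\subsection{Failure of existence}

Let $G^\lambda$ be the resolvent of $H^\lambda=H_0+\lambda\omega$, where $\lambda$ is small, and take $\eta=\lambda^2$. Put $\psi=G^\lambda\delta_0$, $\psi^0=G_0\delta_0$ and
$$
n=\|\psi^0\|=\lambda^{-1}(\im g)^{1/2},\qquad m=\big[\,\|\psi-\psi^0\|\,\big]_2 .
$$
Bessel's inequality for the orthonormal system $(\omega_x)$ and Gaussian integration by parts give
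$$
m^2\ge\sum_x\|\E(\omega_x\psi)\|^2=\lambda^2\sum_x\big\|\E\big(\psi(x)\,G^\lambda\delta_x\big)\big\|^2 .
$$
By translation invariance,
$$
\big\|\E(\psi(x)G^\lambda\delta_x)-\psi^0(x)G_0\delta_x\big\|\le m\,[\psi(x)]_2+n\,[\psi(x)-\psi^0(x)]_2 .
$$
Taking $\ell^2$ norms in $x$, we find $m\ge\lambda(n^2-2nm-m^2)$. On an admissible interval we have $\lambda n\ge c$, so $m\ge c'n$ and $\eta m^2\ge c''$.

Let $f_s=e^{-isH_0}\delta_0$. Denote by $A$, $A^\lambda$ and $A^0$ the unit vectors of $L^2(\R,dE;\ell^2)$ obtained by applying $G$, $G^\lambda$ and $G_0$ to $\sqrt{\eta/\pi}\,f_s$. The operator $\E\,(G^\lambda-G_0)^*(G^\lambda-G_0)$ commutes with translations, hence with $e^{-isH_0}$. We have therefore shown that
\begin{equation}\label{eq:lower}
\E\|A^\lambda-A^0\|^2\ge c\qquad\text{for all }s .
\end{equation}

Expanding in powers of $H_0$ shows that $|(e^{-itH^\lambda}f_s)(x)|\le e^{C_0(t+s)-|x|}$ for $t,s\ge0$, with $C_0=C_0(d)$. Choose integers $R_j$ with $R_0=0$, $R_1$ large and $\log R_j\ge jR_{j-1}^d$. Set
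$$
v(x)=R_j^{-1/2}\log^2R_j\qquad\text{for }4C_0R_{j-1}\le|x|<4C_0R_j .
$$
Then $v\in\ell^p$ for all $p>2d$. Let $R=R_j$, $\lambda=R^{-1/2}\log^2R$ and $s\in[R,2R]$.

In terms of the Bessel function $J_0$ we have $|\langle f_s,f_{s'}\rangle|=|J_0(2s-2s')|^d\le C\jp{s-s'}^{-1}$. This implies, the second bound by Schur's test, that
$$
\sup_{E\in\R}\|A^0(E)\|^2\le C\log R,\qquad \int_R^{2R}|\langle f_s,u\rangle|^2\,ds\le C\log R\;\|u\|^2\quad(u\in\ell^2).
$$
By the first bound and the resolvent identity,
$$
|\langle A-A^\lambda,A^0\rangle|\le C\sqrt{\log R}\,\sum_x|v(x)-\lambda|\,|\omega_x|\,m_s(x),\qquad m_s(x)^2:=\int_\R|(G^\lambda f_s)(x)|^2dE .
$$
For $|x|\ge4C_0R$, Plancherel's theorem gives $m_s(x)^2\le C\eta^{-1}e^{-c\eta|x|}$. Since $\eta R=\log^4R$, these sites contribute $o(1)$ in expectation as $j\to\infty$. For $|x|<4C_0R_{j-1}$ we use the second bound, which yields
$$
\frac1R\int_R^{2R}m_s(x)^2\,ds\le\frac{C\log R}{\eta R}=\frac C{\log^3R}.
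$$
On average over $s$ and $\omega$, these sites contribute at most $CR_{j-1}^d/\log R\le C/j$.

Thus \eqref{eq:lower} also holds for $A$, on average over $s$, when $j$ is large. With $\Omega(t)=e^{itH}e^{-itH_0}\delta_0$, this means
$$
\frac1R\int_R^{2R}2\eta\int_0^\infty e^{-2\eta t}\,\E\|\Omega(s+t)-\Omega(s)\|^2\,dt\,ds\ge\frac c2 .
$$
By dominated convergence, $\Omega(t)$ cannot converge almost surely. By the Kato--Rosenblum theorem and the chain rule, the existence of $W_+$ is unaffected by changing finitely many $\omega_x$. Kolmogorov's zero-one law now proves (a).\qed

\subsection{Failure of completeness}

We may assume that $d+1<p<2d$. Write $x=(x_1,y)\in\Z\times\Z^{d-1}$. Let $0<\gamma\le1/6$, and for $x_1\ge1$ put
$$
\beta=\tfrac12-\tfrac\gamma4,\qquad w=x_1^\beta,\qquad \varrho=x_1^{-\gamma}.
$$
Let $v=(\varrho w)^{-1}$ on the wall
$$
\Lambda=\big\{x:\ x_1\ge1,\ (\tfrac\pi2-\varrho)w\le|y|_\infty\le\tfrac\pi2w\big\},
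$$
and $v=0$ elsewhere. For each $x_1$, the wall contains $O(\varrho w^{d-1})$ sites. Since $p>d+1$, we can fix $\gamma$ so small that $(d-1)\beta-p(\beta-\gamma)<-1$. Then $v\in\ell^p$, and $W_+$ exists almost surely.

\emph{The guided wave.} Let $\zeta$ be smooth, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Put
$$
\Psi_\varrho(y)=\prod_{j=1}^{d-1}\cos(y_j)\,\zeta\Big(\frac{\pi/2-|y_j|}{\varrho}\Big),\qquad y\in\R^{d-1}.
$$
The function $(\Delta+d-1)\Psi_\varrho$ is $O(\varrho^{-1})$ and is supported in $\{\frac\pi2-\varrho\le|y|_\infty\le\frac\pi2\}$. On this set $\Psi_\varrho=O(\varrho)$. Moreover, $\varrho\,\partial_\varrho\Psi_\varrho=O(\varrho)$ everywhere.

Fix $0\ne a\in C_c^\infty(1,2)$. On the support of $a(x_1/t)$, define $\xi\in(0,\pi/2)$ by $2\sin\xi=x_1/t$, and set
\begin{gather*}
S=\xi x_1+2t\cos\xi+2(d-1)t,\qquad \Theta=\frac{\beta|y|^2}{4t}-\frac{(d-1)\,t}{(1-2\beta)w^2},\\
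F=w^{-(d-1)/2}\Psi_\varrho(y/w)\,e^{i\Theta},\qquad B=t^{-1/2}a(x_1/t)\,F,\qquad \phi(t,x)=e^{iS}B .
\end{gather*}
For large $t$ the norm $\|\phi(t)\|$ is bounded above and below, and $\|\phi(t)\|_\infty\le Ct^{-(1+\beta)/2}$.

We have $\partial_{x_1}S=\xi$, $\partial_tS=2\cos\xi+2(d-1)$ and $\partial_{x_1}\xi=(2t\cos\xi)^{-1}$. Each $x_1$-derivative of $B$ costs a factor $O(t^{-1+\gamma})$, and each $y$-derivative a factor $O((\varrho w)^{-1})=O(t^{-1/2+5\gamma/4})$. We expand the finite differences, with remainders of second order in $x_1$ and of fourth order in $y$. This gives
$$
(i\partial_t-H_0)\phi=e^{iS}t^{-1/2}a(x_1/t)\,(iD+\Delta_y)F+O_{\ell^2}(t^{-2+5\gamma}),\qquad D:=\partial_t+\frac{x_1}t\partial_{x_1}.
$$
Using $Dw=\beta w/t$ and $D\varrho=-\gamma\varrho/t$, we compute
$$
(iD+\Delta_y)F=\frac{e^{i\Theta}}{w^{(d-1)/2}}\Big(w^{-2}(\Delta+d-1)\Psi_\varrho+\frac{\beta(1-\beta)|y|^2}{4t^2}\Psi_\varrho-\frac{i\gamma}t\varrho\,\partial_\varrho\Psi_\varrho\Big),
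$$
where $\Psi_\varrho$ and its derivatives are evaluated at $y/w$. The first term is supported in $\Lambda$, so we can write its contribution as $vr_1$. We collect everything else in $r_2$. Then
$$
\|v\phi\|^2+\|r_1\|^2\le Ct^{-\gamma-2\beta}=Ct^{-1-\gamma/2},\qquad \|r_2\|\le Ct^{-1-\gamma/2}.
$$
This proves \eqref{eq:c1}.

To check \eqref{eq:c2}, fix $x$. On the support of $\phi$ we have $t\sim x_1$ and, for large $t$,
$$
\partial_t(S+\Theta)=2\cos\xi+2(d-1)+o(1),\qquad \partial_t^2(S+\Theta)\sim x_1^{-1}.
$$
Van der Corput's lemma yields $|u_s(E)(x)|\le Cw^{-(d-1)/2}e^{-cx_1/s}$, and $u_s(E)(x)$ vanishes unless $x_1\ge s$ and $|y|_\infty\le\pi w/2$. Choose an admissible $I\subset(-2d,-2d+2)$ whose interior contains all values of $-\partial_tS$ on the support of $a$. For $E\notin I$, the first derivative test improves the bound by a factor $x_1^{-1/2}\jp E^{-1}$. Summing over $x$ gives \eqref{eq:c2}.

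\emph{The extra channel.} By Proposition \ref{prop:cook}, the limit $\psi=\lim_{t\to\infty}e^{itH}\phi(t)$ exists almost surely, and it is nonzero. For $\phi_0$ as in \eqref{eq:disp},
$$
|\langle e^{-itH_0}\phi_0,\phi(t)\rangle|\le Ct^{-d/2}\,t^{(1+(d-1)\beta)/2}\to0 .
$$
Hence $\psi\perp\ran W_+$. Since $\phi(t)$ tends weakly to zero, $\psi$ is also orthogonal to all eigenvectors of $H$. The spectrum outside $[-2d,2d]$ is discrete, so Theorem \ref{thm:main}(b) shows that $\psi\in\mathcal H_{\rm ac}(H)$. Finally, $V$ is compact and $H_0\phi=-(\partial_tS)\phi+o(1)$, so
$$
\langle\psi,H\psi\rangle=\lim_{t\to\infty}\langle\phi(t),H_0\phi(t)\rangle\le(-2d+2)\|\psi\|^2 .
$$
Thus $\1_J(H)\psi$ is a nonzero vector of $\mathcal H_{\rm ac}(H)$ orthogonal to $\ran W_+$. This proves (b).\qed

\appendix

\section{The free Green's function}

We prove Lemma \ref{lem:green}, starting from $G_0=i\int_0^\infty e^{itz}e^{-itH_0}dt$. Fix a smooth partition of unity $1=\chi_0(t)+\sum_T\chi(t/T)$ on $[0,\infty)$. Here $T=2,4,8,\dots$, and $\chi\ge0$ is supported in $[1/2,2]$.

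\subsection{Proof of (i) and (ii)}

The critical values of $e$ lie in $2\Z$, so the density of states is smooth and positive near $I$. This gives $\im g\ge c$.

Let $\beta$ be a smooth function equal to $1$ near $I$ and supported in a slightly larger admissible interval. The symbol of $(1-\beta(H_0))G_0$ is smooth uniformly in $z$. So is the symbol of the part of $\beta(H_0)G_0$ coming from $\chi_0$. Both operators therefore have rapidly decaying kernels.

Let $a$ be supported in $[T/2,2T]$ with $|a^{(l)}|\le C_lT^{-l}$, and put $\hat a(\mu)=\int a(t)e^{it\mu}dt$. The kernel of $\int a(t)e^{itE}e^{-itH_0}\beta(H_0)\,dt$ is
\begin{equation}\label{eq:piece}
\int\hat a(E-E')\,\beta(E')\,\check\mu_{E'}(x)\,dE',\qquad \check\mu_{E'}(x)=\int_{\T^d}e^{ix\cdot\xi}\,\delta(e(\xi)-E')\,\frac{d\xi}{(2\pi)^d},
\end{equation}
and $\|\hat a\|_{L^1}\le C$. Thus \eqref{eq:piece} is bounded. For $E'\in J$ the surface $\{e=E'\}$ has nonvanishing Gauss curvature \cite{SV}, so for $I\subset J$ stationary phase gives the bound $C\jp x^{-(d-1)/2}$. Since $|\nabla e|\sim1$ on the support of $\beta\circ e$, integration by parts in $\xi$ shows that \eqref{eq:piece} is $O((T+|x|)^{-l})$ for every $l$, unless $|x|\sim T$. Taking $a(t)=e^{-\eta t}\chi(t/T)$ and summing over $T$ proves (i).

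For (ii), put
$$
U_\zeta=i(1+\zeta)e^{\zeta^2}\int_0^\infty(1-\chi_0(t))\,t^\zeta e^{itz}e^{-itH_0}\beta(H_0)\,dt .
$$
The operator $G_0-U_0$ consists of the two rapidly decaying parts above. For $\re\zeta=(d-1)/2$, the kernel bound follows from the preceding argument with $a(t)=(1+\zeta)e^{\zeta^2}(t/T)^\zeta e^{-\eta t}\chi(t/T)$. For $\zeta=-1+i\tau$, the operator bound follows from
$$
\Big|\tau\int_0^\infty(1-\chi_0(t))\,t^{-1+i\tau}e^{it\mu}\,dt\Big|\le C\jp\tau^2,\qquad\im\mu>0 .
$$
To see this, split the integral at $t=1/|\mu|$ and integrate by parts on each side.

\subsection{Proof of (iii)}

For $d=2$ every admissible interval lies in $J$, and (iii) follows from (i). Let $d\ge3$. We may then assume that $q\le4$. The curvature may now vanish, so we use a fourth moment estimate. An estimate of this kind for $d=3$ is due to Erd\H os and Salmhofer \cite{ES}. Here the integration over $E$ allows a reduction to two dimensions.

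Let
$$
K_T^{(d)}(E,x)=\int\chi(t/T)\,e^{itE}\,(e^{-itH_0}\delta_0)(x)\,dt .
$$
We claim that for every $\epsilon>0$,
\begin{equation}\label{eq:L4}
\|K_T^{(d)}\|_{L^4(\R\times\Z^d)}^4\le C_\epsilon T^{2-d+\epsilon}.
\end{equation}
By Plancherel's theorem, $\|K_T^{(d)}\|_{L^2}^2\le CT$. Given \eqref{eq:L4}, H\"older's inequality yields
$$
\|K_T^{(d)}\|_{L^q}^q\le CT^{d-q(d-1)/2+\epsilon},
$$
and the exponent is negative for small $\epsilon$. For $|x|\ge CT$ the integrand defining $K_T^{(d)}$ is $O(e^{-|x|/2})$, and by the Hausdorff--Young inequality this region is negligible. So $\|\jp x^\theta K_T^{(d)}\|_{L^q}\le CT^{-\theta}$ for small $\theta>0$. The term with $\chi_0$ is also bounded by the Hausdorff--Young inequality. Inserting the factor $e^{-\eta t}$ amounts to convolving in $E$ with the Poisson kernel, which does not increase these norms. Summing over $T$ proves (iii).

It remains to prove \eqref{eq:L4}. Since $(e^{-itH_0}\delta_0)(x)=\prod_ji^{x_j}J_{x_j}(2t)$, we have
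$$
\|K_T^{(d)}\|_{L^4}^4=2\pi\iiint\prod_{l=1}^4\chi(t_l/T)\,\Big(\sum_{n\in\Z}\prod_{l=1}^4J_n(2t_l)\Big)^d\,dt_1\,dt_2\,dt_3,\qquad t_4=t_1+t_2-t_3 .
$$
For $t\ge1$ we have the classical bound $|J_n(t)|\le Ct^{-1/4}(\big||n|-t\big|+t^{1/3})^{-1/4}$, and $J_n(t)$ decays exponentially for $|n|\ge2t$. The inner sum is therefore $O(T^{-1}\log T)$. It is also real, so its square is nonnegative, and
$$
\|K_T^{(d)}\|_{L^4}^4\le C(T^{-1}\log T)^{d-2}\,\|K_T^{(2)}\|_{L^4}^4 .
$$

We are left with $d=2$. The symbol of $K_T^{(2)}(E,\cdot)$ is $T\hat\chi(T(E-e(\xi)))$. By Parseval's identity, the fourth power of its $\ell^4$ norm is an integral over parallelograms in $\T^2$. We write their vertices as $c\pm a\pm b$, with $a,b,c$ uniformly distributed in $\T^2$. Integrating over $E$, we obtain
$$
\|K_T^{(2)}\|_{L^4}^4\le CT^3\int_{\T^6}(1+T\,O)^{-4}\,da\,db\,dc,
$$
where $O$ is the oscillation of $e$ over the four vertices. Let $\Phi(a,b,c)=\sin a\sin b\sin c$ on $\T^3$. For scalars $a,b,c$ and signs $s,s'$,
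$$
\cos(c+sa+s'b)=\cos a\cos b\cos c-s'\partial_a\Phi-s\,\partial_b\Phi-ss'\partial_c\Phi .
$$
Hence $|Z_1+Z_2|\le CO$, where the vectors $Z_j=\nabla\Phi(a_j,b_j,c_j)\in\R^3$ are independent and identically distributed.

A direct computation gives
$$
\det\nabla^2\Phi=\sin a\sin b\sin c\,(\cos^2a+\cos^2b+\cos^2c-1).
$$
The four factors vanish simply and transversally, except at the points where two of the cosines and the remaining sine vanish. Near such a point, using these three quantities as coordinates, the determinant is a nonvanishing multiple of $u_1(u_2^2+u_3^2-u_1^2)$. Therefore $|\det\nabla^2\Phi|^{-\tau}$ is integrable for every $\tau<1$.

By B\'ezout's theorem, the number of regular preimages of a point under $\nabla\Phi$ is bounded. The change of variables formula then shows that $Z_j$ has a density in $L^{1+\tau}(\R^3)$ for every $0<\tau<1$. By Young's inequality, $Z_1+Z_2$ has a density in $L^r(\R^3)$ for every finite $r\ge1$. So the set $\{O\le h\}$ has measure at most $C_\epsilon h^{3-\epsilon}$. Summing over $h=2^j/T$, $j\ge0$, gives $\|K_T^{(2)}\|_{L^4}^4\le C_\epsilon T^\epsilon$. This proves \eqref{eq:L4}.\qed

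\end{document}
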